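\documentclass[notitlepage,leqno,10pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\B}{\mathbb{B}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\CT}{\mathcal{C}_T}
\newcommand{\e}{\varepsilon}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newtheorem{lem}{Lemma}[section]
\newtheorem{pro}[lem]{Proposition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{rem}[lem]{Remark}
\newenvironment{pf}{\noindent{\sc Proof}.\enspace}{\rule{2mm}{2mm}\medskip}
\newenvironment{pfn}{\noindent{\sc Proof}}{\rule{2mm}{2mm}\medskip}

\title{A Bahri--Coron theorem for the equation $\Delta v = 2 v_x \wedge v_y$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
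\maketitle

\noindent {\sc abstract}. - We prove that the equation $\Delta v = 2 v_x\wedge v_y$, with zero Dirichlet datum on a smooth bounded planar domain, has a non-zero solution if and only if the domain is not simply connected. More generally, every compact Riemann surface other than the disk and the sphere carries a solution which vanishes on the boundary, if there is one, and whose image lies on no unit sphere. The energy of this solution is bounded in terms of the modulus of any homologically non-trivial annulus in the surface. On annuli the bound is optimal up to a universal factor.

\section{Introduction}

Given a bounded domain $\Omega\subseteq\R^2$ with smooth boundary, we look for maps $v:\Omega\to\R^3$ such that
\begin{equation}\label{eq:P}
\begin{cases}
\Delta v = 2 v_x\wedge v_y & \text{ in }\Omega,\\
v=0 & \text{ on }\partial\Omega .
\end{cases}
\end{equation}
This system is satisfied by conformal parametrizations of surfaces of mean curvature one. It is variational and conformally invariant, and its Euler functional violates the Palais--Smale condition at infinitely many levels.

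In 1975 H.~Wente, \cite{w2}, proved that \eqref{eq:P} has only the zero solution if $\Omega$ is simply connected, and found non-zero solutions on doubly connected domains by means of an ordinary differential equation. With two or more holes the rotational symmetry behind this construction is lost. F.~Takahashi, \cite{tak}, obtained solutions on some multiply connected domains, under conditions on their conformal type. For a related mixed boundary condition, Y.~Ge, \cite{ge}, treated domains with small holes in the spirit of J.M.~Coron's work \cite{cor}, and Ge and F.~H\'elein, \cite{gh}, treated annuli. To our knowledge, the solvability of \eqref{eq:P} on a general multiply connected domain has remained open.

The model for such a result is the theorem of A.~Bahri and Coron, \cite{bc}, on the equation $-\Delta u=u^{(n+2)/(n-2)}$ in domains with non-trivial homology. S.~Chanillo and A.~Malchiodi, \cite{cm}, stressed the analogy between the two problems. Building on the blow-up analysis of H.~Brezis and Coron, \cite{brc2}, and on the one-bubble expansions of T.~Isobe, \cite{is}, they computed the interaction of several bubbles of degree one, and used it to construct solutions with small non-zero boundary data. See \cite{fwzz} for bubbles of higher degree. Here we prove the counterpart of the Bahri--Coron theorem.

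\begin{thm}\label{t:1}
Let $\Omega\subseteq\R^2$ be a smooth bounded domain. Problem \eqref{eq:P} has a solution $v\not\equiv0$ if and only if $\Omega$ is not simply connected.
\end{thm}

The equation makes sense on any compact connected Riemann surface $\Sigma$ with smooth, possibly empty, boundary:
\begin{equation}\label{eq:S}
\Delta v=2v_x\wedge v_y \quad\text{in every conformal chart of }\Sigma,\qquad v=0\quad\text{on }\partial\Sigma .
\end{equation}
The basic solution on the Riemann sphere $\hat\C$ is the {\em bubble}
\begin{equation}\label{eq:Pi}
\Pi(\xi)=\left(\frac{2\xi}{1+|\xi|^2},\frac{|\xi|^2-1}{1+|\xi|^2}\right),\qquad \xi=(x,y)=x+\ii y .
\end{equation}
We call a solution of \eqref{eq:S} {\em trivial} if its image lies on a unit sphere. When $\partial\Sigma\neq\emptyset$ this means $v\equiv0$. When $\Sigma$ is closed it means $v=b+\Pi\circ\varphi$, with $b\in\R^3$ and $\varphi:\Sigma\to\hat\C$ holomorphic, see Section \ref{s:pre}. On the sphere all solutions are trivial, by Lemma A.1 in \cite{brc2}.

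To state the general result, consider the cylinder
$$
\CT=\{x+\ii y\ :\ x\in\R/2\pi\Z,\ |y|<T\},
$$
which is conformally equivalent to the annulus $\{e^{-T}<|\xi|<e^T\}$.

\begin{thm}\label{t:2}
Problem \eqref{eq:S} has a non-trivial solution if and only if $\Sigma$ is not simply connected. More precisely, suppose that $\CT$ is conformally embedded in $\Sigma$, and that the circle $\{y=0\}$ is non-zero in $H_1(\Sigma;\Z)$. Then there is a smooth non-trivial solution $v$ with
\begin{equation}\label{eq:up}
\int_\Sigma|\nabla v|^2\le160\,\pi\,\lceil 1/T\rceil .
\end{equation}
\end{thm}

\noindent The bound involves neither the genus nor the number of boundary components. Apart from the numerical constant, it cannot be improved.

\begin{thm}\label{t:3}
Every non-zero solution of \eqref{eq:S} on $\Sigma=\overline{\CT}$ satisfies
$$
\int_{\CT}|\nabla v|^2\ge\max\left\{8\pi,\frac{\pi^3}{16\,T}\right\}.
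$$
\end{thm}

\noindent In particular, the solutions of Theorem \ref{t:1} may lie above an arbitrarily large number of levels of non-compactness.

The general scheme of our proof is that of \cite{bc}. If there is no solution, an induction based on a cap product and a boundary operator shows that certain families of $k$ bubbles cannot be pushed below the $k$-th level. On the other hand, for $k$ large the $k^2$ mutual interactions should overcome the $k$ self-interactions. Two difficulties arise for \eqref{eq:S}.

First, as shown in \cite{cm}, the interaction of two bubbles has no sign: it depends on their relative orientation. Orientations have been used to make an interaction attractive in Yang--Mills theory, see C.H.~Taubes, \cite{tau}. We need a single continuous choice which works for all positions of many bubbles. We encode the size and orientation of a bubble in a vector $V\in\C^3$ with $V\cdot V=0$, and we let $V$ depend {\em holomorphically} on the center $a\in\CT$:
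$$
V(a)=(\cos ma,\ \sin ma,\ \ii).
$$
The double pole of the interaction then cancels, and its leading part becomes a Fej\'er kernel with the favorable sign.

Second, there is no positivity with which to control colliding bubbles. Moreover, Palais--Smale sequences contain bubbles of every degree, and these can be degenerate, see \cite{glz}. We avoid collisions by letting each bubble run along its own circle, and using integer homology. We also avoid parametrizing Palais--Smale sequences. Only their limiting energy measures are used, together with a circle-valued function of these measures. On closed surfaces this function has to be defined on the trivial solutions as well, and Abel's theorem makes this possible.

Theorem \ref{t:3} is proved in Section \ref{s:non}. Section \ref{s:ps} deals with Palais--Smale sequences. The test functions are constructed in Sections \ref{s:exp} and \ref{s:fej}, and Section \ref{s:top} contains the topological argument.

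\section{Notation and preliminary facts}\label{s:pre}

We fix a conformal metric on $\Sigma$. If $\partial\Sigma\ne\emptyset$ we set $\HH=H^1_0(\Sigma;\R^3)$. Otherwise $\HH$ is $H^1(\Sigma;\R^3)$ modulo constants, and we use representatives with zero mean. In both cases $\HH$ is a Hilbert space with norm $\|u\|^2=\int_\Sigma|\nabla u|^2$. The dot product is extended to $\C^3$ bilinearly.

For smooth elements of $\HH$ let
$$
Q(u,v,w)=\frac12\int_\Sigma u\cdot(v_x\wedge w_y+w_x\wedge v_y),\qquad Q(u)=Q(u,u,u).
$$
Integration by parts shows that $Q$ is symmetric. By Wente's inequality (\cite{w1}, and the Appendix of \cite{brc}) and a partition of unity, $Q$ extends to $\HH$ with
\begin{equation}\label{eq:wente}
|Q(u,v,w)|\le C\|u\|\,\|v\|\,\|w\| .
\end{equation}
We also have
\begin{equation}\label{eq:weak}
\sup_{\|w\|\le1}|Q(v_n,u,w)|\to0\qquad\text{if } v_n\rightharpoonup0\text{ and }u\text{ is fixed}.
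\end{equation}
Indeed, by \eqref{eq:wente} we may take $u$ smooth, and then the supremum is at most $C\|\nabla u\|_{L^\infty}\|v_n\|_{L^2}$.

We normalize the Euler functional so that the bubble has energy one:
$$
E(u)=\frac3{8\pi}\|u\|^2+\frac1{2\pi}Q(u),\qquad E'(u)[w]=\frac3{4\pi}\big((u,w)+2Q(u,u,w)\big).
$$
Its critical points are the weak solutions of \eqref{eq:S}, and these are smooth up to the boundary, see \cite{w1}, \cite{brc}. Note that
\begin{equation}\label{eq:neh}
E(u)-\frac13E'(u)[u]=\frac1{8\pi}\|u\|^2 .
\end{equation}
A Palais--Smale sequence at level $c$ is a sequence with $E(u_n)\to c$ and $\|E'(u_n)\|\to0$. We shall use the following quantization theorem on the unit disk $D$. A version for closed surfaces is in Appendix A of \cite{mrs}.

\begin{pro}[Brezis--Coron, \cite{brc2}]\label{p:bc}
Let $w_n$ be bounded in $H^1_0(D;\R^3)$, and suppose that $\Delta w_n-2(w_n)_x\wedge(w_n)_y\to0$ in $H^{-1}$. Then, along a subsequence, $\int_D|\nabla w_n|^2\to8\pi d$ for some integer $d\ge0$.
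\end{pro}

The {\em energy measure} of $u\in\HH$ is
$$
\mu(u)=\frac1{8\pi}|\nabla u|^2\,dx\,dy .
$$
We denote by $[a]$ the unit mass at $a\in\Sigma$. A {\em divisor} is a finite, possibly empty, sum of unit masses, with repetitions and boundary points allowed. On finite signed measures we use the norm
$$
\|\lambda\|_*=\sup\left\{\int\chi\,d\lambda\ :\ |\chi|\le1,\ \operatorname{Lip}\chi\le1\right\},
$$
which metrizes weak convergence of non-negative measures of bounded mass. The map $u\mapsto\mu(u)$ is Lipschitz for this norm on bounded subsets of $\HH$.

Finally, let $v$ be a trivial solution, say $|v-b|\equiv1$. Taking the Laplacian of $|v-b|^2$ gives $|\nabla v|^2=-2(v-b)\cdot(v_x\wedge v_y)$. Hence $v$ is weakly conformal, with the same orientation as $\Pi$, and $v=b+\Pi\circ\varphi$ with $\varphi$ holomorphic. If $\partial\Sigma\neq\emptyset$, then $\varphi$ is constant on the boundary, so $v\equiv0$.

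\section{A non-existence result via the Gauss map}\label{s:non}

In this section we show that thin annuli carry no non-zero solutions of moderate energy. The later sections do not depend on it.

\medskip

\begin{pfn} {\sc of Theorem \ref{t:3}.}
A solution satisfies $\|v\|^2=-2Q(v)$. The isoperimetric inequality $32\pi\,Q(v)^2\le\|v\|^6$, valid on planar domains (see \cite{w1}, \cite{brc}), then gives $\|v\|^2\ge8\pi$.

Write $z=x+\ii y$. Since $v_{z\bar z}=\frac12v_x\wedge v_y$, the function $v_z\cdot v_z$ is holomorphic. It equals $-\frac14|v_y|^2$ on the boundary, so it is a real constant. Thus
$$
|v_y|^2-|v_x|^2\equiv\gamma^2\qquad\text{for some }\gamma\ge0 .
$$
If $\gamma=0$, then $\nabla v=0$ on the boundary, and the extension of $v$ by zero is a $C^1$ solution. By the unique continuation theorem of \cite{hw} it vanishes identically, as in \cite{w2} and Proposition 3.1 of \cite{cm}. Hence $\gamma>0$, and $\nu=v_z/|v_z|$ is a smooth map into the unit sphere of $\C^3$. It is purely imaginary on the boundary.

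Let $\langle a,b\rangle=a\cdot\bar b$, and let $P$ be the Hermitian projection onto $\nu^\perp$. From $|v_{z\bar z}|\le|v_z|^2$ we get
$$
|P\nu_{\bar z}|^2\le|v_z|^2=\tfrac14|\nabla v|^2 .
$$
Since $\langle\nu_x,\nu\rangle$ and $\langle\nu_y,\nu\rangle$ are purely imaginary,
$$
\big(|P\nu_{\bar z}|^2-|P\nu_z|^2\big)\,dx\wedge dy=\im\langle\nu_x,\nu_y\rangle\,dx\wedge dy=\tfrac12\,d\,\im\langle\nu,d\nu\rangle .
$$
The form $\im\langle\nu,d\nu\rangle$ vanishes along the boundary, so this expression has zero integral. Therefore
\begin{equation}\label{eq:gauss}
\int_{\CT}|P\nu_y|^2\le2\int_{\CT}\big(|P\nu_z|^2+|P\nu_{\bar z}|^2\big)=4\int_{\CT}|P\nu_{\bar z}|^2\le\|v\|^2 .
\end{equation}

Now fix $x$ and set $e=v_y(x,-T)/\gamma$, so that $|\langle\nu,e\rangle|=1$ at $y=-T$. By Rolle's theorem there is a value of $y$ at which $v_y\cdot e=0$. At that point
$$
|\langle\nu,e\rangle|^2=\frac{(v_x\cdot e)^2}{|v_x|^2+|v_y|^2}\le\frac12 .
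$$
The quantity $|P\nu_y|$ is the speed of the curve $y\mapsto\C\nu(x,y)$ for the Fubini--Study distance $\arccos|\langle\cdot,\cdot\rangle|$. Hence $\int_{-T}^T|P\nu_y|\,dy\ge\pi/4$ for every $x$. By \eqref{eq:gauss} and the Cauchy--Schwarz inequality,
$$
\|v\|^2\ge2\pi\,\frac{(\pi/4)^2}{2T}=\frac{\pi^3}{16\,T}.
$$
\end{pfn}

\section{Palais--Smale sequences and their energy measures}\label{s:ps}

In this section we describe the limits of $\mu(u_n)$ along Palais--Smale sequences, and we define a circle-valued function on them. The first lemma is a standard localization of Proposition \ref{p:bc}.

\begin{lem}\label{l:ps}
Let $u_n$ be a Palais--Smale sequence at level $c$. Then there are a solution $v$ of \eqref{eq:S} and a divisor $\mathfrak d$ such that, along a subsequence, $\mu(u_n)\to\mu(v)+\mathfrak d$. The limit has total mass $c$.
\end{lem}

\begin{pf}
By \eqref{eq:neh} the sequence is bounded and $\|u_n\|^2\to8\pi c$. Passing to a subsequence, write $u_n=v+w_n$, with $w_n\rightharpoonup0$ and $\mu(w_n)\to\lambda$. Then $\mu(u_n)\to\mu(v)+\lambda$, and
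$$
E'(u_n)=E'(v)+E'(w_n)+\frac3\pi\,Q(w_n,v,\cdot).
$$
By \eqref{eq:weak} the last term tends to zero in norm, and $E'(w_n)$ tends to zero weakly. It follows that $E'(v)=0$, and then that $\|E'(w_n)\|\to0$.

For $\chi\ge0$ smooth we have $Q(\chi^3w_n,w_n,w_n)=Q(\chi w_n)$. We test $E'(w_n)$ with $\chi^3w_n$, and use \eqref{eq:wente} and the convergence $w_n\to0$ in $L^2$. This gives
$$
\int\chi^3\,d\lambda\le C\left(\int\chi^2\,d\lambda\right)^{3/2}.
$$
Thus every compact set has $\lambda$-measure either zero or at least $C^{-2}$, and $\lambda$ is supported on a finite set.

For each point $a$ of this set choose a neighborhood $D_a$ in $\Sigma$ which is a smooth closed disk, these disks being disjoint. If $a\in\partial\Sigma$, then $a\in\partial D_a$. Let $\chi_a$ be a smooth function on $\Sigma$, equal to one near $a$ and to zero outside $D_a$. Then $w_n-\sum_a\chi_aw_n\to0$ in $H^1$. Hence $\chi_aw_n\in H^1_0(D_a;\R^3)$ satisfies the assumptions of Proposition \ref{p:bc}, after a conformal map of $D_a$ onto $\overline D$. So $\lambda(\{a\})$ is an integer.
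\end{pf}

Let $\CT\subseteq\Sigma$ be as in Theorem \ref{t:2}. Since $H_1(\Sigma;\Z)$ is free, there is a smooth map $\theta:\Sigma\to S^1\subseteq\C$ whose degree on the circle $\{y=0\}$ is an integer $q\ne0$. If $\Sigma$ is closed, by Hodge theory we choose $\theta$ so that the form $d\theta/(\ii\theta)$ is harmonic. For a divisor we put
$$
\theta\big([a_1]+\dots+[a_j]\big)=\theta(a_1)\cdots\theta(a_j).
$$
For an integer $j\ge1$, let $\M_j$ be the set of measures $\mu(v)+\mathfrak d$ of total mass $j$, where $v$ is a {\em trivial} solution and $\mathfrak d$ is a divisor.

\begin{lem}\label{l:theta}
The set $\M_j$ is compact. There is a continuous map $\Theta_j:\M_j\to S^1$ such that $\Theta_j(\mathfrak d)=\theta(\mathfrak d)$ for every divisor $\mathfrak d$ of mass $j$.
\end{lem}

\begin{pf}
If $\partial\Sigma\ne\emptyset$, then $\M_j$ is the $j$-th symmetric product of $\Sigma$ and the statement is clear. Assume that $\Sigma$ is closed.

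For $\varphi:\Sigma\to\hat\C$ holomorphic and $t\in\hat\C$, let $\varphi^*t$ be the divisor of the solutions of $\varphi=t$, counted with multiplicity. If $\varphi$ is constant we exclude its value, and $\varphi^*t=0$ for all other $t$. By the area formula,
\begin{equation}\label{eq:area}
\mu(\Pi\circ\varphi)=\int_{\hat\C}\varphi^*t\ d\omega(t),
\end{equation}
where $\omega$ is the spherical probability measure.

By Abel's theorem, $\theta(\varphi^*t)$ does not depend on $t$. Indeed, $d\theta/(\ii\theta)$ is the real part of a holomorphic one-form. The trace of that form under $\varphi$ is a holomorphic one-form on $\hat\C$, and so it vanishes. We define
$$
\Theta_j\big(\mu(\Pi\circ\varphi)+\mathfrak d\big)=\theta(\varphi^*t)\,\theta(\mathfrak d).
$$
This depends only on the measure. Its atomic part is $\mathfrak d$, and the remaining part determines the pull-back of the round metric by $\varphi$. For non-constant $\varphi$ this metric determines $\varphi$ up to a rotation, first locally and then globally by analytic continuation. A rotation only permutes the fibers.

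It remains to show that any sequence $\mu(\Pi\circ\varphi_n)+\mathfrak d_n$ in $\M_j$ has a subsequence which converges in $\M_j$, and along which $\Theta_j$ converges to its value at the limit. We may assume that $\mathfrak d_n$ converges, that the $\varphi_n$ have a common degree $d\ge1$, and that the divisors $\varphi_n^*0$, $\varphi_n^*1$, $\varphi_n^*\infty$ converge. Let $F$ be the union of the supports of these three limits. By Montel's theorem we may also assume that $\varphi_n\to\varphi$ locally uniformly on $\Sigma\setminus F$. The limit is constant or takes each value at most $d$ times, so it extends holomorphically to $\Sigma$.

Let $a\in F$. Take a small closed disk $D_a$ around $a$, and a small spherical cap containing $\varphi(D_a)$ in its interior. For $n$ large the cap contains $\varphi_n(\partial D_a)$. So all points outside the cap have the same number of preimages in $D_a$, and along a subsequence this number is a constant $d_a$. By the uniform convergence away from $a$, shrinking the disk and the cap does not change this number for $n$ large. Together with Hurwitz's theorem on $\Sigma\setminus F$, this gives
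$$
\varphi_n^*t\to\varphi^*t+\sum_{a\in F}d_a[a]\qquad\text{for every }t\notin\varphi(F).
$$
Integrating in $t$ and using \eqref{eq:area}, we obtain convergence in $\M_j$. Applying $\theta$ for a single value of $t$, we obtain the convergence of $\Theta_j$.
\end{pf}

\section{The expansion for multiple bubbles}\label{s:exp}

In this section we work on $\CT$. Extension by zero embeds $H^1_0(\CT;\R^3)$ isometrically in $\HH$ and preserves $E$. For bubbles with unit coefficients, the expansion below is essentially the one in Section 7 of \cite{cm}. We need variable coefficients, and we include a proof.

Let $G(a,\xi)$ be the Dirichlet Green's function of $\CT$, written near the diagonal as
$$
G(a,\xi)=-\log|\xi-a|-H(a,\xi).
$$
Consider distinct points $a_1,\dots,a_k\in\CT$ and non-zero vectors
$$
V_i=p_{i1}+\ii\,p_{i2},\qquad p_{i1},p_{i2}\in\R^3,\qquad V_i\cdot V_i=0 .
$$
Thus $p_{i1}$ and $p_{i2}$ are orthogonal and have the same length $r_i$. Let $R_i\in SO(3)$ be determined by $r_iR_ie_\alpha=p_{i\alpha}$, $\alpha=1,2$. We let these data vary in a fixed compact set, and all the estimates below are uniform on it.

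Choose $\tau>0$ so that the closed disks of radius $2\tau$ around the $a_i$ are embedded in $\CT$ and disjoint. Let $B_i$ be the disk of radius $\tau$ around $a_i$. Let $\chi$ be a smooth radial function on $\R^2$, equal to one for $|\sigma|\le\tau$ and to zero for $|\sigma|\ge2\tau$. With $\sigma=\xi-a_i$, set near $a_i$
$$
\delta_i(\xi)=R_i\left[\Pi\Big(\frac{\sigma}{\e r_i}\Big)-e_3\right],\qquad
\Gamma_i^0(\xi)=2\e\sum_{\alpha}p_{i\alpha}\frac{\sigma_\alpha}{|\sigma|^2},
$$
and define on $\CT$
\begin{equation}\label{eq:U}
\Gamma_i(\xi)=2\e\sum_\alpha p_{i\alpha}\frac{\partial G}{\partial a_\alpha}(a_i,\xi),\qquad
U_i=\Gamma_i+\chi(\xi-a_i)\,(\delta_i-\Gamma_i^0).
\end{equation}
Here $\partial/\partial a_\alpha$ acts on the $\alpha$-th coordinate of the first argument. The singularities cancel, so $U_i$ is smooth. It vanishes on $\partial\CT$ and depends continuously on $(a_i,V_i)$. We introduce the interaction matrix
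\begin{equation}\label{eq:M}
M_{il}=\sum_{\alpha,\beta}p_{i\alpha}\cdot p_{l\beta}\,\frac{\partial^2G}{\partial\xi_\alpha\partial a_\beta}(a_l,a_i)\qquad(i\ne l).
\end{equation}
The entries $M_{ii}$ are defined by the same formula, with $-H$ in place of $G$.

\begin{pro}\label{p:exp}
Let $g(s)=3s^2-2s^3$, and let $u=\sum_is_iU_i$ with $s_i\in[0,2]$. As $\e\to0$ we have, uniformly,
\begin{equation}\label{eq:exp}
E(u)=\sum_ig(s_i)+3\e^2\sum_{i,l}(s_i-2s_i^2)\,s_l\,M_{il}+O(\e^3),
\end{equation}
\begin{equation}\label{eq:conc}
\Big\|\mu(u)-\sum_is_i^2[a_i]\Big\|_*\to0 .
\end{equation}
\end{pro}

\begin{pf}
For $\tau\le|\sigma|\le2\tau$ the difference $\delta_i-\Gamma_i^0$ is $O(\e^2)$ in $C^2$. Hence, outside the disks $B_i$, we have $u=O(\e)$ in $C^1$ and $\Delta u=O(\e^2)$. In $B_i$ we have
$$
u=s_i\delta_i+h_i,\qquad h_i=s_i(\Gamma_i-\Gamma_i^0)+\sum_{l\ne i}s_l\Gamma_l ,
$$
where $h_i$ is harmonic and $O(\e)$ in $C^1$. Since $|\nabla\Pi|^2=8(1+|\xi|^2)^{-2}$ has integral $8\pi$, this proves \eqref{eq:conc}.

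The bubble satisfies $\Delta\delta_i=2(\delta_i)_x\wedge(\delta_i)_y=-|\nabla\delta_i|^2R_i\Pi(\sigma/(\e r_i))$. Moreover $|\delta_i|\le C\e/|\sigma|$ and $|\Delta\delta_i|\le C\e^2/|\sigma|^4$. It follows that
$$
\int_{B_i}|\delta_i|=O(\e),\qquad-\int_{B_i}\delta_i\cdot\Delta\delta_i=8\pi+O(\e^3).
$$
Setting $b_i=-\int_{B_i}h_i\cdot\Delta\delta_i$, we find
\begin{equation}\label{eq:dir}
\|u\|^2=-\int u\cdot\Delta u=\sum_i\big(8\pi s_i^2+s_ib_i\big)+O(\e^3).
\end{equation}

The complement of the disks contributes $O(\e^3)$ to $Q(u)$. In $B_i$ we expand the cubic term and integrate by parts. The boundary terms are $O(\e^3)$, since $\delta_i$, $h_i$ and their gradients are $O(\e)$ on $\partial B_i$. So the contribution of $B_i$ is
$$
s_i^3\int_{B_i}\delta_i\cdot(\delta_i)_x\wedge(\delta_i)_y+3s_i^2\int_{B_i}h_i\cdot(\delta_i)_x\wedge(\delta_i)_y+3s_i\int_{B_i}\delta_i\cdot(h_i)_x\wedge(h_i)_y+O(\e^3).
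$$
The third integral is also $O(\e^3)$. Hence
\begin{equation}\label{eq:vol}
Q(u)=-\sum_i\Big(4\pi s_i^3+\frac32s_i^2b_i\Big)+O(\e^3).
\end{equation}

To compute $b_i$, expand $h_i$ in homogeneous harmonic polynomials of $\sigma$. The components $\Pi_1,\Pi_2$ contain only the first angular mode, and $\Pi_3$ is radial. With $\Pi$ evaluated at $\sigma/(\e r_i)$, this gives
$$
b_i=\sum_\alpha R_ie_\alpha\cdot\partial_\alpha h_i(a_i)\int_{B_i}|\nabla\delta_i|^2\,\Pi_\alpha\,\sigma_\alpha+R_ie_3\cdot h_i(a_i)\int_{B_i}|\nabla\delta_i|^2\,\Pi_3 .
$$
We have $\int_{\R^2}|\nabla\Pi|^2\Pi_\alpha\xi_\alpha=4\pi$ for $\alpha=1,2$, and $\int_{\R^2}|\nabla\Pi|^2\Pi_3=0$. So the two integrals above are $4\pi\e r_i+O(\e^3)$ and $O(\e^2)$ respectively. Therefore
$$
b_i=4\pi\e\sum_\alpha p_{i\alpha}\cdot\partial_\alpha h_i(a_i)+O(\e^3)=8\pi\e^2\sum_ls_lM_{il}+O(\e^3).
$$
Inserting this in \eqref{eq:dir} and \eqref{eq:vol} we obtain \eqref{eq:exp}.
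\end{pf}

\section{The role of the Fej\'er kernel}\label{s:fej}

When all the $s_i$ equal one, \eqref{eq:exp} reads $E(u)=k-3\e^2\sum_{i,l}M_{il}+O(\e^3)$. In this section we make this sum positive while the points run independently around the cylinder. From now on
\begin{equation}\label{eq:choice}
N=\lceil1/T\rceil,\qquad m=10N,\qquad k=20N,\qquad V_i=(\cos ma_i,\ \sin ma_i,\ \ii),
\end{equation}
where $a_i$ is regarded as a complex number modulo $2\pi$. Then
$$
V_i\cdot V_l=\cos m(a_i-a_l)-1,
$$
and in particular $V_i\cdot V_i=0$. We write the Fej\'er kernel as
$$
F_m(\sigma)=\frac{\sin^2(m\sigma/2)}{\sin^2(\sigma/2)}=\sum_{n\in\Z}(m-|n|)_+\,e^{\ii n\sigma}.
$$

\begin{lem}\label{l:fej}
With the choice \eqref{eq:choice}, the function $\Phi(a_1,\dots,a_k)=\sum_{i,l}M_{il}$ extends continuously to all of $(\CT)^k$. If all the $a_i$ lie on $\{y=0\}$, then $\Phi\ge5kN^2$.
\end{lem}

\begin{pf}
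We write
$$
G(a,\xi)=-\log\Big|2\sin\frac{\xi-a}2\Big|-K(a,\xi).
$$
For $\sigma=\xi-a$, the first term equals $-\frac12|\sigma_2|+\sum_{n\ge1}n^{-1}e^{-n|\sigma_2|}\cos n\sigma_1$. The function $K(a,\cdot)$ is the harmonic extension of its boundary values. With $\xi=x+\ii y$ and $a=x'+\ii y'$, we find
\begin{equation}\label{eq:K}
K=-\frac T2+\frac{yy'}{2T}+\sum_{n\ge1}\frac{e^{-nT}}n\left[\frac{\cosh ny\,\cosh ny'}{\cosh nT}+\frac{\sinh ny\,\sinh ny'}{\sinh nT}\right]\cos n(x-x').
\end{equation}
This is smooth on $\CT\times\CT$.

For a holomorphic function $\psi$ one has
$$
\sum_{\alpha,\beta}p_{i\alpha}\cdot p_{l\beta}\,\frac{\partial^2}{\partial\xi_\alpha\partial a_\beta}\re\psi(\xi-a)=-\re\big[(V_i\cdot V_l)\,\psi''(\xi-a)\big].
$$
For $i\neq l$ we take $\psi=-\log(2\sin(\sigma/2))$, so that $\psi''=1/(4\sin^2(\sigma/2))$. At $(a,\xi)=(a_l,a_i)$ the right-hand side is then $\frac12\re F_m(a_i-a_l)$. For $i=l$ we take $\psi=-\log(2\sin(\sigma/2)/\sigma)$, which is holomorphic near $0$, and the right-hand side vanishes. Since $F_m(0)=m^2$,
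\begin{equation}\label{eq:Phi}
\Phi=\frac12\sum_{i,l}\re F_m(a_i-a_l)-\frac{km^2}2-\sum_{i,l}\sum_{\alpha,\beta}p_{i\alpha}\cdot p_{l\beta}\,\frac{\partial^2K}{\partial\xi_\alpha\partial a_\beta}(a_l,a_i).
\end{equation}
This formula gives the continuous extension.

Now let the $a_i=x_i$ be real. Then $p_{i1}=(\cos mx_i,\sin mx_i,0)$ and $p_{i2}=e_3$, so the terms with $\alpha\ne\beta$ drop out. By \eqref{eq:K}, at $y=y'=0$ we have
$$
K_{xx'}=\sum_{n\in\Z}c_ne^{\ii n(x-x')},\qquad K_{yy'}=\sum_{n\in\Z}d_ne^{\ii n(x-x')},\qquad
c_n=\frac{|n|e^{-|n|T}}{2\cosh nT},\qquad d_n=\frac{|n|e^{-|n|T}}{2\sinh|n|T},
$$
with $d_0=1/(2T)$. Using $\sinh t\ge t$ and $N\ge1/T$, we get
\begin{equation}\label{eq:cd}
0\le c_n\le d_n\le\frac N2\,e^{-|n|/N}.
\end{equation}
Put
$$
S_n=\Big|\sum_ie^{\ii nx_i}\Big|^2,\qquad P_L=\sum_n\Big(1-\frac{|n|}L\Big)_+S_n .
$$
Since $c_n$ and $S_n$ are even in $n$, formula \eqref{eq:Phi} becomes
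\begin{equation}\label{eq:Phi2}
\Phi=\frac m2P_m-\frac{km^2}2-\sum_nc_nS_{n+m}-\sum_nd_nS_n .
\end{equation}

We bound the last two sums by the classical majorant principle, see Chapter 7 of \cite{mon}. As $F_N\ge0$ on the real line, for every integer $n_0$
$$
\sum_n\Big(1-\frac{|n|}N\Big)_+S_{n+n_0}=\frac1N\sum_{i,l}F_N(x_i-x_l)\,e^{\ii n_0(x_i-x_l)}\le P_N .
$$
By convexity between consecutive multiples of $N$,
$$
e^{-|n|/N}\le\sum_{j\in\Z}e^{-|j|}\Big(1-\frac{|n-jN|}N\Big)_+ .
$$
Since $\sum_je^{-|j|}=\frac{e+1}{e-1}<\frac94$, it follows from \eqref{eq:cd} that each of the last two sums in \eqref{eq:Phi2} is at most $\frac98NP_N$. Finally $P_N\le P_m$ and $P_m\ge S_0=k^2$. Hence
$$
\Phi\ge\Big(5-\frac94\Big)NP_m-50kN^2\ge\frac{11}4Nk^2-50kN^2=5kN^2 .
$$
\end{pf}

By Lemma \ref{l:fej} and uniform continuity, we can fix small and {\em distinct} numbers $y_1,\dots,y_k$ such that
\begin{equation}\label{eq:pos}
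\Phi(x_1+\ii y_1,\dots,x_k+\ii y_k)\ge1\qquad\text{for all }x_1,\dots,x_k\in\R/2\pi\Z .
\end{equation}
The points $a_i=x_i+\ii y_i$ never collide, so Proposition \ref{p:exp} applies uniformly in the $x_i$. Let $\B=\{\zeta\in\C:|\zeta|\le2\}$, and define the continuous map
\begin{equation}\label{eq:f}
f_\e:\B^k\to\HH,\qquad f_\e(\zeta)=\sum_{i=1}^ks_iU_i,\qquad\zeta_i=s_ie^{\ii x_i}.
\end{equation}

\begin{pro}\label{p:below}
For $\e$ sufficiently small, $\max_{\B^k}E\circ f_\e<k$.
\end{pro}

\begin{pf}
On $[0,2]$ we have $g\le1$, with equality only at $s=1$. By \eqref{eq:pos}, the coefficient of $\e^2$ in \eqref{eq:exp} is at most $-1$ when $(s_1,\dots,s_k)$ lies in a fixed neighborhood of $(1,\dots,1)$. There $E\circ f_\e\le k-\e^2+O(\e^3)$. Outside this neighborhood $\sum_ig(s_i)\le k-c$ for some $c>0$, and $E\circ f_\e\le k-c+O(\e^2)$.
\end{pf}

\section{Proof of Theorems \ref{t:1} and \ref{t:2}}\label{s:top}

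In this section we keep the choices \eqref{eq:choice} and \eqref{eq:pos}, and we assume by contradiction that
\begin{equation}\label{eq:hyp}
\text{every solution of \eqref{eq:S} with }\|v\|^2\le8\pi k\text{ is trivial.}
\end{equation}
Homology is singular, with integer coefficients.

\subsection{Deformations}

By Lemma \ref{l:ps} and \eqref{eq:hyp}, there is no Palais--Smale sequence at a non-integer level $c<k$. The usual gradient flow therefore gives the following property.

\medskip
\noindent {\bf (D)} {\em If $1\le j\le k$ and $j-1<c<c'<j$, there is a deformation of $\HH$, along which $E$ does not increase, carrying $\{E\le c'\}$ into $\{E<c\}$.}
\medskip

\noindent For $1\le j\le k$ and $r>0$, set
$$
O_j(r)=\{u\in\HH\ :\ \dist(\mu(u),\M_j)<r\},
$$
where the distance refers to $\|\cdot\|_*$. These sets are open and bounded. We fix some constants, in the following order.

By Lemma \ref{l:theta} and Tietze's theorem, there is $r>0$ such that each $\Theta_j$ extends continuously, with values in $S^1$, to the $3r$-neighborhood of $\M_j$ in the space of measures. Since $\mu$ is Lipschitz on bounded sets, there is $c_1>0$ such that $O_j(2r)$ is at distance at least $c_1$ from $\HH\setminus O_j(3r)$ for each $j$.

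By Lemma \ref{l:ps} and \eqref{eq:hyp}, every Palais--Smale sequence at level $j$ eventually lies in $O_j(r)$. So there are $c_2,\eta_0>0$ such that, for each $j$,
\begin{equation}\label{eq:grad}
\|E'(u)\|\ge c_2\qquad\text{if }|E(u)-j|\le\eta_0\text{ and }u\notin O_j(r).
\end{equation}

Next choose $\kappa\in(0,\frac14)$ with $k\big((1+2\kappa)^2-1\big)<r/2$. Then choose $\eta\in(0,\frac14)$ such that
$$
2\eta<\min\{\eta_0,c_1c_2\},\qquad g(s)\le1-2\eta\quad\text{for }s\in[0,2],\ |s-1|\ge\kappa .
$$
By \eqref{eq:wente}, decreasing $\eta$ if necessary, we also have
\begin{equation}\label{eq:mp}
E\ge0\text{ on some ball around }0\in\HH,\qquad E\ge\eta\text{ on its boundary.}
\end{equation}

Finally, by Propositions \ref{p:exp} and \ref{p:below}, we fix $\e$ so small that $f=f_\e$ satisfies on $\B^k$
\begin{equation}\label{eq:fprop}
\Big|E(f(\zeta))-\sum_ig(s_i)\Big|<\eta,\qquad\Big\|\mu(f(\zeta))-\sum_is_i^2[a_i]\Big\|_*<\frac r2,\qquad E(f(\zeta))<k .
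\end{equation}
We define the open sets
$$
X_j=\{E<j+\eta\},\qquad A_j=\{E<j-\eta\}\qquad(0\le j\le k),
$$
$$
\mathcal N_j=X_j\cap O_j(3r),\qquad Y_j=A_j\cup\mathcal N_j\qquad(1\le j\le k).
$$

\begin{lem}\label{l:def}
For $1\le j\le k$ there is a deformation $\rho_t$ of $\HH$, $t\in[0,1]$, along which $E$ does not increase, which fixes the points of $O_j(r)$, and such that $\rho_1(X_j)\subseteq Y_j$.
\end{lem}

\begin{pf}
Take a locally Lipschitz function $\chi:\HH\to[0,1]$ which vanishes on $O_j(r)\cup\{|E-j|\ge\eta_0\}$ and equals one on $\{|E-j|\le\eta\}\setminus O_j(2r)$. By \eqref{eq:grad}, the vector field $-\chi\nabla E/\|\nabla E\|$ is locally Lipschitz and bounded. We follow its flow for a time $3\eta/c_2$.

Consider a trajectory which starts in $X_j$ and does not end in $A_j$. It stays in $\{|E-j|\le\eta\}$, so its total loss of energy is at most $2\eta$. Outside $O_j(2r)$ it has unit speed and loses energy at a rate at least $c_2$. Hence it must visit $O_j(2r)$. Afterwards it cannot leave $O_j(3r)$, because this would cost at least $c_1c_2>2\eta$. So it ends in $\mathcal N_j$.
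\end{pf}

\subsection{Removing one bubble}

Let a space $Y=A\cup\mathcal N$ be the union of two open subsets, let $A'\subseteq A$, and let $\vartheta\in H^1(\mathcal N)$. Excision, the cap product and the boundary operator of a triple give a homomorphism
\begin{equation}\label{eq:L}
\Lambda_\vartheta:\ H_n(Y,A)\cong H_n(\mathcal N,\mathcal N\cap A)\xrightarrow{\ \cap\,\vartheta\ }H_{n-1}(\mathcal N,\mathcal N\cap A)\cong H_{n-1}(Y,A)\xrightarrow{\ \partial\ }H_{n-2}(A,A').
\end{equation}
It is additive in $\vartheta$, and natural with respect to maps which respect the sets $A$, $\mathcal N$, $A'$.

We first compute it in the parameter space. For $J\subseteq\{1,\dots,k\}$ with $|J|=j$, let
$$
\B^J=\{\zeta\in\B^k\ :\ \zeta_i=0\text{ for }i\notin J\}.
$$
This is a $2j$-cell. We give it the complex orientation, and denote by $[\B^J]$ the class it defines in any pair containing $(\B^J,\partial\B^J)$. For $j\geq1$ it is covered by the relatively open sets
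$$
W_J=\{|s_i-1|<2\kappa\text{ for all }i\in J\},\qquad L_J=\{|s_i-1|>\kappa\text{ for some }i\in J\}.
$$
For $i\in J$, let $\vartheta_i\in H^1(W_J)$ be the class of the map $e^{\ii x_i}:W_J\to S^1$.

\begin{lem}\label{l:model}
For $(Y,A,\mathcal N,A')=(\B^J,L_J,W_J,\partial\B^J)$ and $i\in J$, we have
$$
\Lambda_{\vartheta_i}[\B^J]=\pm[\B^{J\setminus\{i\}}]\qquad\text{in }H_{2j-2}(L_J,\partial\B^J),
$$
with a sign depending only on $j$.
\end{lem}

\begin{pf}
In polar coordinates, $(W_J,W_J\cap L_J)$ is the product of a $j$-torus with the pair formed by an open $j$-cube and the complement of a smaller closed cube. The class $[\B^J]$ corresponds to the product of the two fundamental classes. The cap product with $\vartheta_i$ replaces the torus by the subtorus $\{x_i=0\}$, up to sign. In $H_{2j-1}(\B^J,L_J)$ the result is therefore represented by the cell
$$
\{\zeta\in\B^J\ :\ \zeta_i\in[0,2]\}=[0,2]\times\B^{J\setminus\{i\}} .
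$$
All the faces of this cell lie in $\partial\B^J$, except $\{\zeta_i=0\}$. This proves the formula. A relabeling of the complex coordinates preserves the orientations and commutes with \eqref{eq:L}, so the sign depends only on $j$.
\end{pf}

Since $g(0)=0$ and $g(2)=-4$, it follows from \eqref{eq:fprop} and the choice of $\eta$ that
\begin{equation}\label{eq:incl}
f(\B^J)\subseteq X_j,\qquad f(L_J)\subseteq A_j,\qquad f(\partial\B^J)\subseteq A_{j-1}.
\end{equation}
By \eqref{eq:fprop} and the choice of $\kappa$,
\begin{equation}\label{eq:near}
\Big\|\mu(f(\zeta))-\sum_{i\in J}[a_i]\Big\|_*<r\qquad\text{for }\zeta\in W_J .
\end{equation}
In particular $f(W_J)\subseteq X_j\cap O_j(r)\subseteq\mathcal N_j$. We define
$$
\beta_J=f_*[\B^J]\in H_{2j}(X_j,A_j).
$$
For $J=\emptyset$ this is the class of the point $0$ in $H_0(X_0,A_0)$. Recall that $q\ne0$ is the degree of $\theta$ on $\{y=0\}$.

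\begin{pro}\label{p:ind}
For $1\le j\le k$ there is a homomorphism $\Lambda_j:H_{2j}(X_j,A_j)\to H_{2j-2}(X_{j-1},A_{j-1})$ such that
$$
\Lambda_j\beta_J=q\sum_{i\in J}\beta_{J\setminus\{i\}}\qquad\text{whenever }|J|=j .
$$
\end{pro}

\begin{pf}
Let $\vartheta\in H^1(\mathcal N_j)$ be the class of the map $\Theta_j\circ\mu:\mathcal N_j\to S^1$. We apply \eqref{eq:L} to $(Y_j,A_j,\mathcal N_j,A_{j-1})$. By (D), the inclusion $\iota:(X_{j-1},A_{j-1})\to(A_j,A_{j-1})$ is a homotopy equivalence of pairs. Consider the composition
\begin{equation}\label{eq:comp}
H_{2j}(X_j,A_j)\xrightarrow{(\rho_1)_*}H_{2j}(Y_j,A_j)\xrightarrow{\ \Lambda_\vartheta\ }H_{2j-2}(A_j,A_{j-1})\xrightarrow{\ \iota_*^{-1}\ }H_{2j-2}(X_{j-1},A_{j-1}),
\end{equation}
where $\rho_1$ is given by Lemma \ref{l:def}.

The homotopy $\rho_t\circ f$ is stationary on $W_J$ and maps $L_J$ into $A_j$. So it is a homotopy of maps $(\B^J,\partial\B^J)\to(Y_j,A_j)$, and $(\rho_1)_*\beta_J=f_*[\B^J]$ in $H_{2j}(Y_j,A_j)$.

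By \eqref{eq:near}, for $\zeta\in W_J$ the segment from $\mu(f(\zeta))$ to $\sum_{i\in J}[a_i]$ lies in the domain of $\Theta_j$. Hence $\Theta_j\circ\mu\circ f$ is homotopic on $W_J$ to $\prod_{i\in J}\theta(x_i+\ii y_i)$. This means that
$$
f^*\vartheta=q\sum_{i\in J}\vartheta_i .
$$
By \eqref{eq:incl}, the naturality of \eqref{eq:L} and Lemma \ref{l:model}, the composition \eqref{eq:comp} sends $\beta_J$ to $\pm q\sum_{i\in J}\beta_{J\setminus\{i\}}$. The sign depends only on $j$, and we absorb it in the definition of $\Lambda_j$.
\end{pf}

\subsection{Conclusion}

\begin{pfn} {\sc of Theorem \ref{t:2}.}
Assume \eqref{eq:hyp}. Applying Proposition \ref{p:ind} $k$ times, we obtain
$$
\Lambda_1\cdots\Lambda_k\,\beta_{\{1,\dots,k\}}=q^k\,k!\ \beta_\emptyset\qquad\text{in }H_0(X_0,A_0).
$$
By \eqref{eq:mp}, the path component of $0$ in $X_0$ does not meet $A_0$. So $\beta_\emptyset$ has infinite order, and $\beta_{\{1,\dots,k\}}\ne0$.

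On the other hand $\max E\circ f<k$, by \eqref{eq:fprop}. By (D), $f$ can be deformed into $A_k$ without increasing $E$, and hence $\beta_{\{1,\dots,k\}}=0$. This contradiction shows that there is a non-trivial solution with $\|v\|^2\le8\pi k=160\pi N$, which is \eqref{eq:up}.

If $\Sigma$ is not simply connected, its interior contains a smooth simple closed curve which is non-zero in $H_1(\Sigma;\Z)$. A tubular neighborhood of this curve is conformally equivalent to some $\CT$, so a non-trivial solution exists. If $\Sigma$ is simply connected, it is conformally the disk or the sphere. All solutions are then trivial, by \cite{w2} and by Lemma A.1 of \cite{brc2} respectively.
\end{pfn}

\noindent Theorem \ref{t:1} is the case $\Sigma=\overline\Omega$.

\begin{rem}
(a) By conformal invariance, Theorem \ref{t:1} holds for $H^1_0$ solutions on every bounded finitely connected domain none of whose boundary components is a point.

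(b) When $\partial\Sigma\neq\emptyset$ the solutions we find are not conformal, since a conformal solution would have zero Cauchy data on the boundary.

(c) The argument gives one solution, together with its rotations. It does not decide whether every multiply connected domain carries infinitely many solutions modulo rotations.
\end{rem}

\end{document}
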